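\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\T{\mathbb T}
\newcommand\Pone{\mathbb P^1}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cZ{\mathcal Z}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\fix{fix}
\DeclareMathOperator\fpr{fpr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\AGL{AGL}
\DeclareMathOperator\PGammaL{P\Gamma L}

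\begin{document}

\title[Monodromy groups of polynomials]{The Monodromy Groups of Polynomials of Large Degree in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which permutation groups of degree $n$ occur as the socle of the monodromy group of an indecomposable polynomial in characteristic $p$, for every $p$ and every $n$ exceeding an absolute constant. There are eight families. Three of them consist of orthogonal and unitary groups, and we realize these by explicit polynomials, in every rank and over every finite field. The exceptional polynomials of Guralnick, Rosenberg and Zieve are the members of rank one and characteristic two of our construction.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $f\in k[X]$ have degree $n>1$. We assume that $f$ is \emph{separable}, meaning that $f'\ne0$. The \emph{monodromy group} of $f$ is the Galois group $G$ of $f(X)-t$ over $k(t)$, viewed as a permutation group on the $n$ roots. This group is primitive if and only if $f$ is \emph{indecomposable}, that is, not a composition of two polynomials of smaller degree. It is doubly transitive if and only if $(f(X)-f(Y))/(X-Y)$ is irreducible. Many questions about value sets, decompositions and factorizations of polynomials reduce to the question of which primitive groups arise in this way.

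In characteristic zero the answer is due to Feit \cite{Fe} and M\"uller \cite{Mu}: once $n>31$, the only groups are the cyclic, dihedral, alternating and symmetric ones. In characteristic $p$, Guralnick and Saxl \cite{GS}, extending \cite{FGS}, obtained a list of candidates from the transitivity of the inertia group at infinity. Their method does not use the genus, and there is no analogue of Riemann's existence theorem to decide which candidates come from polynomials. Abhyankar \cite{Ab} realized the projective linear groups. The groups with socle $\PSL_2(q)$ and degree $q(q-1)/2$ are the subject of the papers of Guralnick and Zieve \cite{GZ} and of Guralnick, Rosenberg and Zieve \cite{GRZ}. That case was needed for the classification of exceptional polynomials, which has recently been finished \cite{Fan,Exc}. The problem of describing all indecomposable polynomials whose group is neither alternating nor symmetric is raised in \cite[\S1]{GZ}.

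We settle the group-theoretic part of this problem in large degree. Recall that the \emph{socle} of a finite group is the product of its minimal normal subgroups. Throughout, $q>1$ denotes a power of $p$.

\begin{thm}\label{main}
There is a constant $n_0$, independent of $k$ and $p$, with the following property. A permutation group of degree $n>n_0$ is the socle of the monodromy group of a separable indecomposable polynomial over $k$ if and only if it is one of these:
\begin{enumerate}
\item a regular elementary abelian group, where $n$ is prime or $n=q$;
\item $A_n$;
\item $A_q$ acting on unordered pairs, where $n=q(q-1)/2$;
\item $A_d\times A_d$ in product action, where $n=d^2$, $p$ is odd and $d\in\{q,2q\}$;
\item $\PSL_m(q)$ acting on points, where $m\ge2$ and $n=(q^m-1)/(q-1)$;
\item $\Omega_{2m+1}(q)$ acting on nondegenerate hyperplanes of minus type, where $m\ge1$ and $n=q^m(q^m-1)/2$;
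\item $\mathrm P\Omega^+_{2m}(q)$ acting on an orbit of nonsingular points, where $m\ge2$ and $n=q^{m-1}(q^m-1)/\gcd(2,q-1)$;
\item $\mathrm{PSU}_{2m}(q)$ acting on nonsingular points, where $m\ge2$ and $n=q^{2m-1}(q^{2m}-1)/(q+1)$.
\end{enumerate}
\end{thm}

For even $q$, case (vi) is the action of $\mathrm{Sp}_{2m}(q)$ on quadratic forms of minus type. For $m=2$, case (vii) is the diagonal action of $\PSL_2(q)\times\PSL_2(q)$.

A single formula yields all of the orthogonal examples. Let $D_j$ be the Dickson polynomial, so that $D_j(\alpha+\beta,\alpha\beta)=\alpha^j+\beta^j$. For even $q$ put $\T(X)=X+X^2+X^4+\dots+X^{q/2}$.

\begin{thm}\label{orth}
Let $a\in k\setminus\{0,1\}$, and let $(M,Z,E)$ be one of the triples
\begin{itemize}
\item[(a)] $(1,\,X,\,0)$, with $m\ge2$;
\item[(b)] $(X^2-\nu,\,X^q-X,\,X^q+X)$, with $m\ge1$, $p$ odd, and $\nu$ a nonsquare in $\F_q$;
\item[(c)] $(X,\,\T(X)+1,\,\T(X))$, with $m\ge1$ and $p=2$.
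\end{itemize}
If $m$ has its least permitted value, assume $q\ge4$. Put $h=m-1$ and
\[
P=M^{q^h}+\sum_{j=0}^{h-1}Z^{q^j(q^h+1)},\qquad \xi=Z^{q^h},\qquad R=Z^{q^{2h}}-Z+E^{q^h}-a\xi .
\]
Then
\begin{equation}\label{F}
F:=\frac{D_{q+1}(R,aP)+a\xi R^q}{P^q}
\end{equation}
equals $f(X^{\gcd(2,q-1)})$ for a separable indecomposable polynomial $f$. In case \textup{(a)} the monodromy group of $f$ is $\mathrm O^+_{2m}(q)/\{\pm1\}$, acting as in \textup{(vii)}. In cases \textup{(b)} and \textup{(c)} it is $\mathrm O_{2m+1}(q)/\{\pm1\}$, acting as in \textup{(vi)}.
\end{thm}

Taking $m=1$ in (c) gives the polynomials of \cite{GRZ}. The unitary examples appear at the excluded value $a=0$.

\begin{thm}\label{unit}
Let $m\ge2$ and $h=2m-1$. The equation
\[
f(X^{q+1})=\bigl(X^{q^{2h}}-X\bigr)^{q+1}\Big/\Bigl(1+\sum_{j=0}^{h-1}X^{q^j(q^h+1)}\Bigr)^q
\]
defines a separable indecomposable polynomial $f$ whose monodromy group is $\mathrm{PGU}_{2m}(q)$, acting as in \textup{(viii)}.
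\end{thm}

Fried \cite{Fr} proved that in characteristic zero $(f(X)-f(Y))/(X-Y)$ is irreducible for every indecomposable $f$ of composite degree. Theorem~\ref{main} shows where this fails in characteristic $p$.

\begin{cor}\label{cor}
Suppose $n>n_0$ is neither a prime nor a power of $p$. There is a separable indecomposable $f\in k[X]$ of degree $n$ with $(f(X)-f(Y))/(X-Y)$ reducible if and only if $n$ has one of the forms
\[
\frac{q(q-1)}2,\qquad 4q^2,\qquad \frac{q^{m-1}(q^m-1)}{\gcd(2,q-1)},\qquad \frac{q^{2m-1}(q^{2m}-1)}{q+1}\qquad(m\ge2).
\]
\end{cor}

We do not compute $n_0$, describe the point stabilizers in case (i), or list all polynomials having a given group. The `only if' half of Theorem~\ref{main} depends on the classification of finite simple groups. Theorems \ref{orth} and \ref{unit} do not.

To exclude a group, we compare the Riemann--Hurwitz formula for $f$ with the analogous formula for a much smaller representation of $G$, in which the inertia group at infinity has too many invariants. Arguments of this kind go back to Scott \cite{Sc}; see \cite{Gu} for positive characteristic, and \cite{NZ} for product actions in characteristic zero. To compute the groups of our polynomials, we identify their roots with the vectors of given norm in the solution space of three additive equations. Abhyankar, Inglis and Elkies \cite{Ab2,AI,El} used additive equations with an invariant form to construct covers with classical Galois groups. The additional requirement here is that the primitive cover should have genus zero and a totally ramified point.

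The paper is organized as follows. Section~\ref{ram} collects formulas about ramification. In Section~\ref{groups} we derive the large-degree part of the list of candidates; the group theory there is essentially that of \cite{GS}. Sections \ref{cross} and \ref{product} remove the candidates which do not occur. We construct the polynomials in Section~\ref{construct} and find their groups in Section~\ref{mono}. The last section supplies the remaining examples and proves Theorem~\ref{main} and Corollary~\ref{cor}.

\textbf{Notation.} We write $\Sigma$ for the set of roots of $f(X)-t$, and $\cC\to\Pone$ for the Galois closure of $f$. We fix an inertia group $I\le G$ over $t=\infty$; it is transitive on $\Sigma$. A finite group is \emph{inertial} if it has a normal Sylow $p$-subgroup with cyclic quotient. If $\sigma$ permutes a finite set $\Lambda$, then $\fix_\Lambda(\sigma)$ is its number of fixed points and $\fpr_\Lambda(\sigma)=\fix_\Lambda(\sigma)/|\Lambda|$. The word `large' and the symbols $O$ and $o$ refer to $n\to\infty$, and are uniform in $p$.

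\section{Ramification and orbits}\label{ram}

Let $\cC\to\cD$ be any Galois cover of curves over $k$, with group $G$. Choose a point above each branch point, and consider its ramification groups $J_0\ge J_1\ge\cdots$ in the lower numbering. Give $J=J_i$ the weight $c_J=|J_i|/|J_0|$. A sum over $J$ will run over the nontrivial ramification groups at all the chosen points, with repetitions. At a wildly ramified point, the sum of the weights with $i\ge1$ is the largest break in the upper numbering. It is at least $1/|J_0:J_1|$, and it cannot increase on passing to a quotient of $J_0$ \cite[Ch.~IV]{Se}.

A finite $G$-set $\Lambda$ determines a cover $\cC_\Lambda\to\cD$ of degree $|\Lambda|$, with one component for each orbit. Let $\eps(\Lambda)$ be the sum of $2g-2$ over the genera $g$ of these components, divided by $|\Lambda|$. Let $\omega_\Lambda(J)$ be the number of $J$-orbits on $\Lambda$ divided by $|\Lambda|$; this is the average of $\fpr_\Lambda$ over $J$. Plainly $\eps(\Lambda)\ge-2\omega_\Lambda(G)$. Put $\mu(\sigma)=\sum_{J\ni\sigma}c_J/|J|$. The Riemann--Hurwitz formula reads
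\begin{equation}\label{RH}
\eps(\Lambda)-(2g_\cD-2)=\sum_Jc_J\bigl(1-\omega_\Lambda(J)\bigr)=\sum_{\sigma\ne1}\mu(\sigma)\bigl(1-\fpr_\Lambda(\sigma)\bigr).
\end{equation}
Hence any two $G$-sets satisfy
\begin{equation}\label{compare}
\eps(\Lambda')-\eps(\Lambda)=\sum_Jc_J\bigl(\omega_\Lambda(J)-\omega_{\Lambda'}(J)\bigr).
\end{equation}
Also, for any prime $\ell\ne p$, the sum of the genera of the components of $\cC_\Lambda$ is
\begin{equation}\label{H1}
\tfrac12\dim\Hom_G\bigl(\Q_\ell^\Lambda,H^1(\cC,\Q_\ell)\bigr).
\end{equation}

For the Galois closure of a polynomial, \eqref{RH} becomes
\begin{equation}\label{RHf}
\sum_Jc_J\bigl(1-\omega_\Sigma(J)\bigr)=2-2/n .
\end{equation}

\begin{lemma}\label{GOS}
Let $G$ be the monodromy group of $f$, and let $W\ne0$ be a self-dual $\F_\ell G$-module, where $\ell\ne p$. Put $w(J)=\dim W^J/\dim W$. Then
\[
\sum_Jc_J\bigl(w(J)-\omega_\Sigma(J)\bigr)\le2w(G).
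\]
\end{lemma}

\begin{proof}
View $W$ as a sheaf on the complement of the branch locus, and take its direct image on $\Pone$. By the Grothendieck--Ogg--Shafarevich formula \cite[Thm.~V.2.12]{Mi}, its Euler characteristic is $\bigl(2-\sum c_J(1-w(J))\bigr)\dim W$. Both $H^0$ and $H^2$ have dimension $\dim W^G$, so $\sum c_J(1-w(J))\ge2-2w(G)$. Subtract this from \eqref{RHf}.
\end{proof}

\section{The candidate groups}\label{groups}

In this section and the next two, $f$ is indecomposable. We use the following consequence of the work of Li and Xia \cite[Thm.~1.1, the remarks after it, and Props.~4.1, 4.3]{LX}.

\begin{thm}\label{LX}
With finitely many exceptions, the socle of an almost simple primitive group having a solvable transitive subgroup is either $A_d$ acting on points or unordered pairs, or one of the groups in \textup{(v)--(viii)} with $q$ replaced by an arbitrary prime power $r$.
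\end{thm}

We begin with groups preserving a product structure. Suppose that $G\le\Sym(\Delta)\wr S_s$ and $\Sigma=\Delta_1\times\dots\times\Delta_s$, where $s\ge2$ and each $\Delta_i$ is a copy of a set $\Delta$ of size $d\ge5$. Then $G$ is transitive on $[s]=\{1,\dots,s\}$. Let $N$ be the kernel of this action, and let $I_{(i)}$ be the stabilizer of $i$ in $I$. The \emph{component} $L$ is the group induced on $\Delta_1$ by the stabilizer of $1$ in $G$. For $S\subseteq[s]$ put $\Delta_S=\prod_{i\in S}\Delta_i$, and let $\Sigma_j$ be the disjoint union of the $\Delta_S$ with $|S|=j$.

Write $\Q_\ell^{\Delta_i}=\Q_\ell\oplus\rho_i$. Then $\Q_\ell^\Sigma$ is the direct sum of the $G$-modules
\[
\Pi_j=\bigoplus_{|S|=j}\ \bigotimes_{i\in S}\rho_i\qquad(0\le j\le s).
\]
Since $f$ is a polynomial, each $\Pi_j$ with $j\ge1$ has no $I$-invariants and contributes nothing to \eqref{H1}.

\begin{lemma}\label{comp}
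In this situation $d=q$, unless $s=2$, $p$ is odd and $d=2q$. In suitable coordinates, both maps $\cC_{\Sigma_1}\to\cC_{[s]}\to\Pone$ are polynomials. In particular, $I$ is transitive on $\Sigma_1$, and $L$ is the monodromy group of a polynomial of degree $d$.
\end{lemma}

\begin{proof}
We have $\Q_\ell^{\Sigma_1}=\Q_\ell^{[s]}\oplus\Pi_1$. So the connected curves $\cC_{\Sigma_1}$ and $\cC_{[s]}$ have the same genus and the same number of points over $\infty$. The map between them is therefore totally ramified at these points, and the common genus is zero. In particular, $I_{(i)}$ is transitive on $\Delta_i$.

Let $\ell\ne p$ be prime, and let $d_\ell$ be the $\ell$-part of $d$. A Sylow $\ell$-subgroup $Y$ of $I$ is cyclic, and its orbits on $\Sigma$ have length divisible by $d_\ell^s$. Each Sylow $\ell$-subgroup of $I_{(i)}$ has an orbit of length $d_\ell$ on $\Delta_i$. Thus $Y\cap N$ has an orbit of length at most $d_\ell$ on each $\Delta_i$, and hence also on $\Sigma$, because it is a cyclic $\ell$-group. As $|Y:Y\cap N|\le s$, we get $d_\ell^{s-1}\le s$. This proves the first assertion.

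It follows that $p\mid d$. Each point over $\infty$ now contributes at least $d$ to the different of $\cC_{\Sigma_1}\to\cC_{[s]}$, which has degree $2d-2$. So there is only one such point.
\end{proof}

\begin{prop}\label{cand}
If $n$ is large, then either the socle of $G$ appears in Theorem~\ref{main}, or it is $\PSL_m(r)$ acting on points with $p\nmid r$, or $G$ preserves a product structure whose component is primitive and almost simple.
\end{prop}

\begin{proof}
We go through the cases of the O'Nan--Scott theorem \cite[Ch.~4]{DM}. Note first that if $p\nmid r$, then an inertial subgroup of $\PGammaL_2(r)$ has order $O(r\log r)$. This follows from Dickson's list of subgroups, since an inertial subgroup of a Borel subgroup of $\PGL_2(r)$ is then cyclic.

A twisted wreath group, or a product action group with diagonal component, preserves a product structure in which $d$ is divisible by three primes. Lemma~\ref{comp} excludes these. If $G$ is affine and $p\nmid n$, then the Sylow $p$-subgroup of $I$ has trivial orbits, so $I$ is generated by an $n$-cycle. An affine group contains an $n$-cycle only if $n$ is prime or $4$.

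Suppose $G$ is almost simple, and apply Theorem~\ref{LX}. If $A_d$ acts on pairs, then $I$ is a solvable primitive group of degree $d$ which is not cyclic, so $d$ is a power of $p$. Now consider (vi)--(viii), with $r=\ell^e$ and $\ell\ne p$. The first paragraph excludes $\Omega_3(r)$. In the other cases the $\ell$-part of $n$ is at least $r^{\max(2,m-1)}/2$, and $I$ contains an $\ell$-element of at least this order. But $\ell$-elements of $G$ have order $O(\ell em)=O(rm)$, so $n$ is bounded.

Finally, suppose $G$ has diagonal type. Then its socle is $T^s$ with $T$ simple and $s\ge2$, while $n=|T|^{s-1}$ and $G/T^s\le\Out(T)\times S_s$. Let $\tau$ be the $p'$-part of $|T|$. We have $\tau>|T|^{1/2}$ (see \cite{KLST}) and $|\Out(T)|=O(\log|T|)$. The group $I$ has a cyclic subgroup of order $\tau^{s-1}$, whose intersection with $T^s$ has index at most $2^s|\Out(T)|$ and order at most $\tau$. This bounds $n$ if $s\ge3$.

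If $s=2$, we obtain $\tau=O(b^2\log|T|)$, where $b$ is the largest order of an element of $T$. This fails for alternating groups of large degree and for groups of Lie type of large rank. So let $T$ come from an algebraic group of bounded rank $l$ with $h$ positive roots, and let $r$ be its field parameter, so that $|T|\asymp r^{2h+l}$. Then $b=O(r^l)$, and every Sylow subgroup of $T$ has order $O(r^h)$. Thus $r^{h+l}=O(r^{2l}\log r)$, which forces $h=l$ and $T=\PSL_2(r)$. If $p\nmid r$, the first paragraph gives $|I|=O(r^2\log^2r)$, which is less than $n$. So we are in case (vii) with $m=2$.
\end{proof}

\section{Linear groups in cross characteristic}\label{cross}

This section is devoted to the following result.

\begin{prop}\label{crossprop}
If $\PSL_m(r)\le G\le\PGammaL_m(r)$, acting on points, and $p\nmid r$, then $n$ is bounded by an absolute constant.
\end{prop}

Suppose instead that $n$ is large. Write $r=\ell^e$, $V=\F_r^m$, $\omega=\omega_\Sigma$ and $\lambda=\log n$, so that $em=O(\lambda)$. For $J\le G$ put $J^0=J\cap\PGL_m(r)$. Huppert \cite{Hu} showed that, with finitely many exceptions, a solvable linear group which is transitive on nonzero vectors is one-dimensional semilinear. Thus $I\le\Gamma\mathrm L_1(r^m)/\F_r^*$.

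For $\sigma\in G^0$, let $\nu(\sigma)$ be the least rank of $\tilde\sigma-1$, where $\tilde\sigma$ ranges over the lifts of $\sigma$ to $\mathrm{GL}(V)$. Counting points in eigenspaces gives
\begin{equation}\label{fpr}
\fpr_\Sigma(\sigma)\le r^{-\nu(\sigma)}+2n^{-1/2}.
\end{equation}
If $\sigma\notin G^0$, its fixed points lie in independent subgeometries over a proper subfield, and $\fpr_\Sigma(\sigma)\le2n^{-1/2}$. Hence $1-\omega(J)\ge1/5$ whenever $J\ne1$, and $\sum c_J\le10$ by \eqref{RHf}.

We apply Lemma~\ref{GOS} to $W_j=\End_{\F_r}(V^{\otimes j})$, which is self-dual under the trace form. Write $w_j$ for the associated function. Galois descent gives $w_j(J)=w_j(J^0)/|J:J^0|$.

If $J$ is inertial, then $J^0$ has a normal $\ell'$-subgroup $J'$ whose quotient is a cyclic $\ell$-group. An $\ell$-element of order $c$ has Jordan blocks of size at most $c$. Therefore
\begin{equation}\label{index}
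w_j(J)\ge w_j(K)/|J:K|\qquad\text{whenever }J'\le K\le J^0 .
\end{equation}
Moreover $w_j(J')$ is the average over $J'$ of $|\chi/m|^{2j}$, where $\chi$ is the Brauer character of $V$. In particular $w_j(J')\ge1/|J'|$, and so
\begin{equation}\label{reg}
w_j(J)\ge1/|J|.
\end{equation}

\begin{lemma}\label{big}
Some inertia group contains an element $\sigma\ne1$ with $\fpr_\Sigma(\sigma)>\lambda^{-5}$.
\end{lemma}

\begin{proof}
Take $j=2$ if $m\ge3$, and $j=4$ if $m=2$. If the lemma fails, then \eqref{reg} gives $\omega(J)\le w_j(J)+\lambda^{-5}$ for each ramification group $J$. Since $\omega(I)=1/n$, Lemma~\ref{GOS} yields $w_j(I)-2w_j(G)\le O(\lambda^{-5})$. We will show that
\begin{equation}\label{twice}
\dim_{\F_r}W_j^{I^0}>2\dim_{\F_r}W_j^{G^0}.
\end{equation}
As $|I:I^0|\le|G:G^0|\le e$, this gives $w_j(I)-2w_j(G)\ge1/(em^{2j})$. That is a contradiction, because $em^{2j}=O(\lambda^4)$.

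Over $\overline\F_\ell$ there is a basis in which $I^0$ lies in the group generated by the diagonal matrices and a cyclic permutation of the basis. Consider the matrix units of $W_j$ indexed by two $j$-tuples which are rearrangements of one another. They are fixed by the diagonal matrices, and are permuted in orbits of length at most $m$. There are $2m^2-m$ of them if $m\ge3$, and $70$ if $m=2$. So the left side of \eqref{twice} is at least $5$ or $35$, respectively.

It remains to see that the invariants of $\SL_m(r)$ have dimension $2$ or $14$, respectively. These are the dimensions for the algebraic group $\SL_m$ in every characteristic, since $V^{\otimes j}$ is a tilting module. A root element acts on $W_j$ by a polynomial of degree at most $8$ in its parameter. So if $r>8$, the finite and algebraic groups have the same invariants.

If $r\le8$, then $m$ is large. For independent $x,y\in V$, the subgroup fixing $x$ and $y$ has fixed space $\langle x,y\rangle^{\otimes2}$ in $V^{\otimes2}$. An invariant endomorphism thus maps $x\otimes y$ to a combination of $x\otimes x$, $x\otimes y$, $y\otimes x$ and $y\otimes y$, with coefficients independent of $x$ and $y$. Bilinearity forces the first and last coefficients to vanish.
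\end{proof}

By \eqref{fpr}, the element in Lemma~\ref{big} lies in $G^0$ and satisfies $r^{\nu(\sigma)}\le2\lambda^5$. Hence $m=\lambda^{1+o(1)}$, and both $e$ and $\nu(\sigma)$ are $O(\log m)$. Put $b=m^{1/4}$, and call an element of $G^0$ \emph{small} if $\nu\le b$. Every element of $G$ which is not small has $\fpr_\Sigma=O(m^{-2})$. Write $w=w_1$.

\begin{lemma}\label{small}
Every inertial $J\le G$ satisfies $w(J)\ge\omega(J)-O(m^{-3/2})$. If $J$ contains a nontrivial small element, then $w(J)\ge\frac65\omega(J)-O(m^{-3/2})$.
\end{lemma}

\begin{proof}
In view of \eqref{reg}, only the second assertion needs proof. Let $K$ be generated by $J'$ and the small elements of $J$. Then $\omega(J)\le\omega(K)/|J:K|+O(m^{-2})$, so by \eqref{index} we may assume $J=K$. Since $J/J'$ is a cyclic $\ell$-group, we have $J=\langle J',\sigma\rangle$ for a single small element $\sigma$.

Let $h$ be the number of elements of $J'$ with $\nu\le2b$. For these $|\chi|\ge m-4b$, so $w(J')\ge(1-o(1))h/|J'|$. Each coset of $J'$ contains at most $h$ small elements. The average of $\fpr_\Sigma$ over the small elements of $J$ is at most $3/4+o(1)$, since there is a nontrivial one. Therefore
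\[
\omega(J)\le\bigl(\tfrac34+o(1)\bigr)w(J')+O(m^{-2}).
\]

Extend scalars to $\overline\F_\ell$. The algebra $\End_{J'}(V)$ is a product of matrix algebras, of sizes $n_i$ with $\sum n_i^2=m^2w(J')$. On this algebra, the map $\alpha\mapsto\sigma\alpha\sigma^{-1}-\alpha$ has kernel $\End_J(V)$. Its image $U$ consists of elements whose ranks in the matrix algebras have sum at most $2b$. We bound $\dim U$ as in \cite{Fl}. If $\alpha_0\in U$ has maximal total rank, then every element of $U$ maps $\ker\alpha_0$ into the image of $\alpha_0$. Hence $\dim U\le4b\max n_i$, and
\[
w(J)\ge w(J')-\frac{4b}m\sqrt{w(J')}\ge\frac{19}{20}\,w(J')-\frac{80b^2}{m^2}.
\]
The two displayed inequalities give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{crossprop}]
Let $K$ be the inertia group supplied by Lemma~\ref{big}. It lies over a finite point, because nontrivial elements of $I^0$ have $\nu\ge m/2$. Since $w(G)\le m^{-2}$, Lemmas \ref{GOS} and \ref{small} show that both $w(I)$ and $\omega(K)$ are $O(m^{-3/2})$.

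If $I$ is cyclic then $w(I)\ge1/(em)$, as the centralizer of a matrix has dimension at least $m$. This is too large, so $\infty$ is wildly ramified. The $p'$-part of $I\cap(\F_{r^m}^*/\F_r^*)$ is normal in $I$, and in the quotient the Sylow $p$-subgroup has index at most $em$. So the largest upper break over $\infty$ is at least $1/(em)$. Now \eqref{RHf} gives
\[
2-\frac2n\ge\bigl(1-\omega(K)\bigr)+\Bigl(1-\frac1n\Bigr)+\frac1{5em}.
\]
Thus $\omega(K)\ge1/(5em)$, which is again too large.
\end{proof}

\section{Product actions}\label{product}

We return to the notation of Lemma~\ref{comp}.

\begin{prop}\label{prodprop}
Suppose the component $L$ is primitive and almost simple. If $n$ is large, then the socle of $G$ is as in case \textup{(iv)} of Theorem~\ref{main}.
\end{prop}

Suppose there is a sequence of counterexamples with $n\to\infty$. We may assume that each of $s$ and $d$ either is constant or tends to infinity. If $d\to\infty$, then Lemma~\ref{comp} and Propositions \ref{cand} and \ref{crossprop} show that $L\ge A_d$, since the $p'$-part of $d$ is at most $2$. In this case $N\ge A_d^s$.

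\begin{lemma}\label{triples}
For a transitive inertial group of degree $d$, the number of orbits on ordered triples tends to infinity with $d$.
\end{lemma}

\begin{proof}
Suppose there are $c$ orbits. A maximal chain of block systems has length at most $c$. Each step yields a primitive inertial group, say of degree $d'$. Such a group lies in $\AGL_1(d')$, so it has at least $d'$ orbits on triples. Thus $d'\le c$ and $d\le c^c$.
\end{proof}

\begin{lemma}
The number $s$ is bounded.
\end{lemma}

\begin{proof}
There is a fixed $j$ such that $I_{(1)}$ has more than twice as many orbits on $\Delta_1^j$ as $L$ does. If $d\to\infty$, take $j=3$ and use Lemma~\ref{triples}. If $d$ is constant, take $j$ large: the ratio of the two numbers tends to the index of a solvable subgroup of $L$, which is at least $5$. Let $\Lambda$ be the disjoint union of the sets $\Delta_i^j$. Then $\omega_\Lambda(I)-2\omega_\Lambda(G)\ge1/(sd^j)$.

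Suppose $s\ge2j$. Let $\sigma\in G$ move $h$ elements of $[s]$, and put $x_i=\fpr_{\Delta_i}(\sigma)$ for each fixed $i$. Then $\fpr_\Sigma(\sigma)\le d^{-h/2}\prod x_i$. If $h<s/2$, the inequality of the means gives
\[
\fpr_\Sigma(\sigma)\le\frac{d^{-h/2}}{s-h}\sum x_i^{s-h}\le\frac1s\sum x_i^j=\fpr_\Lambda(\sigma).
\]
So in all cases $\fpr_\Sigma\le\fpr_\Lambda+d^{-s/4}$. Also $\fpr_\Sigma(\sigma)\le1-2/d$ for $\sigma\ne1$, so $\sum c_J\le2d$ by \eqref{RHf}. Now \eqref{compare} yields
\[
2\omega_\Lambda(G)\ge\eps(\Sigma)-\eps(\Lambda)\ge\omega_\Lambda(I)-d^{-s}-2d^{1-s/4},
\]
which is false for large $s$.
\end{proof}

From now on $s$ is constant and $d\to\infty$; implied constants may depend on $s$. Put $\cD=\cC/N$ and $K=I\cap N$. Let $\cZ_S\to\cD$ be the connected cover attached to the $N$-set $\Delta_S$, and let $\gamma_j$ be the largest genus of a curve $\cZ_S$ with $|S|=j$. Each $\cZ_S$ has at most $s!$ points over $\infty$. So the Riemann--Hurwitz formula gives
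\begin{equation}\label{growth}
2\gamma_s-2\ge d^{s-j}(2\gamma_j-1)-s!\qquad(j<s).
\end{equation}

\begin{lemma}\label{gamma3}
If $s\ge3$ then $\gamma_3\to\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Delta_1^3\sqcup\Delta_2^3\sqcup\Delta_3^3$ and $\Lambda'=\Delta_1\times\Delta_2\times\Delta_3$. The inequality of the means gives $\fpr_\Lambda\ge\fpr_{\Lambda'}$ on $N$. Apply \eqref{compare} to $\cC\to\cD$, and keep only the term $J=K$. Since $N$ has $15$ orbits on $\Lambda$, we get $2\gamma_3+8\ge d^3\omega_\Lambda(K)-s!$. The right side tends to infinity by Lemma~\ref{triples}.
\end{proof}

\begin{lemma}\label{three}
We have $s\le3$. If $s=3$, then $\gamma_1=0$ and $IN=G$.
\end{lemma}

\begin{proof}
Put $\Phi_j=\sum_{\sigma\notin N}\mu(\sigma)\fix_{\Sigma_j}(\sigma)$. By \eqref{RH},
\[
\Phi_j=|\Sigma_j|\bigl(\eps(\Sigma_j\times G/N)-\eps(\Sigma_j)\bigr).
\]
The components belonging to $\Sigma_j\times G/N$ are the curves $\cZ_S$ with $|S|=j$. Hence $\Phi_j=O(\gamma_j+1)$. Since $\cC_\Sigma$ has genus zero, also $\gamma_s=O(\Phi_s+1)$.

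Let $\sigma\notin N$. Then $\fix_\Sigma(\sigma)$ is the product of the numbers $\fix_{\Delta_S}(\sigma)\le d$, taken over the cycles $S$ of $\sigma$ on $[s]$. Suppose $s\ge4$. If there are $s-1$ cycles, then two of them have length one. If there are $s-2$, then one has length at most two. So in every case
\[
\fix_\Sigma(\sigma)\le d^{s-3}\bigl(1+\fix_{\Sigma_1}(\sigma)+\fix_{\Sigma_2}(\sigma)\bigr).
\]
As $\gamma_0\le\gamma_1\le\gamma_2$, it follows that $\gamma_s=O(d^{s-3}(\gamma_2+1))$. Now \eqref{growth} gives first $\gamma_2=0$ and then $\gamma_3=O(1)$, contrary to Lemma~\ref{gamma3}.

If $s=3$ then $\fix_\Sigma(\sigma)\le d(1+\fix_{\Sigma_1}(\sigma))$, and the same argument gives $\gamma_1=0$. If $IN\ne G$, then $IN/N$ has order $3$ and $\cD$ has two points over $\infty$. Moreover $K=I_{(i)}$ is transitive on each $\Delta_i$. So $\cZ_1\to\cD$ is totally and wildly ramified at both points, which is impossible in genus zero.
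\end{proof}

For both $s=2$ and $s=3$ we can now write $k(\cD)=k(u)$ and $k(\cZ_1)=k(x)$, where $u=g(x)$ for a polynomial $g$, and where $G/N$ acts on $u$ by affine maps.

\begin{lemma}\label{snotp}
We have $s\ne p$.
\end{lemma}

\begin{proof}
Suppose $s=p$. Choose a point of $\Sigma$ whose stabilizer in $N$ fixes $x$, and an element $\sigma\in G$ which fixes this point and induces the cycle $(1\,2\cdots s)$. After scaling $u$ we have $\sigma(u)=u+1$. So $y=\sigma(x)$ satisfies $g(y)-g(x)=1$, and hence all zeros and poles of $y-x$ lie over $\infty$.

If $s=2$, then $y-x$ is a function on $\cC_\Sigma$, which has only one point over $\infty$. If $s=3$, it is a function on $\cZ_{12}$, and this curve also has only one such point. Indeed, the Sylow $3$-subgroup $I_1$ of $I$ is transitive on $\Sigma$, so it has no invariants on $\Pi_1$ or $\Pi_2$. Hence $I_1\cap N$ has none on $\rho_1$, $\rho_2$ or $\rho_1\otimes\rho_2$, and is transitive on $\Delta_1\times\Delta_2$.

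Thus $y-x$ is constant. But $k(x)\ne k(y)$, since $N\ge A_d^s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prodprop}]
If $s=2$, then Lemmas \ref{comp} and \ref{snotp} put us in case (iv). So let $s=3$ and $p\ne3$. We will contradict Lemma~\ref{gamma3}. The inertial group $G/N$ has order $3$, and we may assume it multiplies $u$ by cube roots of unity. The Sylow $p$-subgroup $K_1$ of $K$ is transitive on $\Sigma$. Also $\cZ_{12}=\cC_{\Sigma_2}$ has genus zero by \eqref{H1}, since $\Q_\ell^{\Sigma_2}=\Q_\ell^{G/N}\oplus\Pi_1\oplus\Pi_1\oplus\Pi_2$.

Let $\delta(J)$ be the average over $J$ of $(\fix_{\Delta_1}-\fix_{\Delta_2})^2$. For the cover $\cC\to\cD$, formula \eqref{compare} gives
\[
\sum_Jc_J\,\delta(J)=d^2\bigl(2\eps(\Delta_1\times\Delta_2)-\eps(\Delta_1^2)-\eps(\Delta_2^2)\bigr)\le4 .
\]
The group $K$ has the same rank $c$ on each $\Delta_i$. Since $\delta(K)=2c-2$ and $\delta(K_1)>0$, we have $c=2$. So $K$ induces $\AGL_1(d)$ on each $\Delta_i$. Thus $K_1$ is the product of the three translation groups, $|K:K_1|=d-1$, and $\delta(K_1)=2d-2$. The terms for $K$ and $K_1$ already have sum $4$. Hence $K_2\ne K_1$, and every inertia group over a finite point has the same permutation character on $\Delta_1$ and $\Delta_2$, and likewise on $\Delta_3$.

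Next we compute the different of $\cZ_1\to\cD$ over $\infty$. The three quotients $\AGL_1(d)$ of $K$ have a single positive lower break $\kappa$, which is the same for all three and is prime to $p$. The different exponent is $d-1+\kappa$, so $\kappa\le d-1$. By \cite[Prop.~IV.9]{Se}, the group $K/K_1$ acts on $K_1/K_2$ through the tame character, and on each translation group through its $\kappa$-th power, up to Frobenius twists. Hence $\kappa$ is congruent to a power of $p$ modulo $d-1$, and so $\kappa=1$. The finite part of the different of $\cZ_1\to\cD$ therefore has degree exactly $d-2$. For $\cZ_{12}\to\cZ_1$, which is also wild over $\infty$, it has degree at most $d-2$.

Suppose a finite point of $\cD$ has a wild inertia group which moves $h>0$ points of each $\Delta_i$. At least two of the points of $\cZ_1$ above it are tame, and the ramification indices of the tame points have sum $d-h$. A tame base change of degree $e$ multiplies the Swan conductor by $e$. So over a tame point of index $e$, the different of $\cZ_{12}\to\cZ_1$ has degree at least $h/2+e$. The total is at least $d$, a contradiction. Thus all finite branch points are tame.

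A nonzero finite branch point would be one of three with the same cycle type. Its inertia group would then move $h$ points of $\Delta_1$ with $2\le h<2d/3$. Each of the three would contribute at least $(d-h)h/2\ge d-2$ to the different of $\cZ_{12}\to\cZ_1$, which is impossible. So $u=0$ is the only finite branch point.

Let $\sigma$ generate an inertia group in $G$ over $u=0$, and put $\tau=\sigma^3$. We have shown that $\tau$ has exactly two cycles on $\Delta_1$. The number of $\langle\tau\rangle$-orbits on $\Sigma$ fixed by $\sigma$ is the average over $i$ of
\[
\fix_\Sigma(\sigma\tau^i)=\fix_{\Delta_1}(\tau^{3i+1}),
\]
and each cycle of $\tau$ contributes at most $1$ to this average. So the tame cyclic cubic cover $\cZ_{123}\to\cC_\Sigma$ has at most two ramified points over $u=0$, one over $\infty$, and none elsewhere. Hence $\gamma_3\le1$, which is the desired contradiction.
\end{proof}

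\section{Construction of the polynomials}\label{construct}

In this section we show that \eqref{F} is a polynomial, and describe its fibers by additive equations. Each triple in Theorem~\ref{orth} satisfies $M^q-M=ZE$. So do the triples
\begin{equation}\label{hom}
(c,\,X,\,0)\quad(\text{with }m\ge2)\qquad\text{and}\qquad(X^2+c,\,X^q-X,\,X^q+X),
\end{equation}
for any $c\in\F_q$ and any $p$. For any of these triples, and any $a\in k\setminus\{1\}$, define $P$, $\xi$, $R$ and $F$ as in Theorem~\ref{orth}. The sum in $P^q-P$ telescopes, and gives the basic identity
\begin{equation}\label{basic}
P^q-P=\xi\,(R+a\xi).
\end{equation}
Let $\alpha$ and $\beta$ be the roots of $Y^2-RY+aP$. Then
\begin{equation}\label{ab}
(\alpha+a\xi)(\beta+a\xi)=aP^q,\qquad
F=\frac{\alpha^q(\alpha+a\xi)}{P^q}+\frac{\beta^q(\beta+a\xi)}{P^q},
\end{equation}
and the two summands of $F$ have product $a^{q+1}$.

\begin{lemma}\label{poly}
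The function $F$ has a pole of order $q^{m-1}(q^m-1)\deg Z$ at infinity. For the triples \textup{(a)}, \textup{(b)} and \textup{(c)} it is a polynomial.
\end{lemma}

\begin{proof}
Both $R$ and $R+a\xi$ have degree $q^{2h}\deg Z$, and $\deg P\le\deg R$ by \eqref{basic}. So the numerator of $F$ has the same degree as $R^q(R+a\xi)$. By \eqref{basic}, the pole has order $q\deg R-\deg\xi$, as claimed.

In (a), (b) and (c) the polynomials $M$ and $Z$ are coprime. Hence so are $P$ and $\xi$, and $P$ divides $R+a\xi$. This settles the case $a=0$. If $a\ne0$, work in the completed local ring at a zero of $P$. There $R$ is a unit, so we may take $\alpha$ to be divisible by $P$. Then $\alpha+a\xi$ is a unit, and \eqref{ab} shows that $P^q$ divides $\beta+a\xi$. Both summands of $F$ are therefore regular.
\end{proof}

Fix $u$ and $v=a/u$ with $u^{q+1}+v^{q+1}=t$, and consider the equations
\begin{equation}\label{system}
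z^q=y+u\,\xi(x),\qquad y^q=z+v\,\xi(x),\qquad vy+uz=R(x).
\end{equation}
For $\zeta^{q+1}=1$, the system is preserved by the maps which fix $x$ and send $(u,v,y,z)$ to
\begin{equation}\label{H}
(\zeta u,\,\zeta^{-1}v,\,\zeta y,\,\zeta^{-1}z)\qquad\text{or}\qquad(\zeta v,\,\zeta^{-1}u,\,\zeta z,\,\zeta^{-1}y).
\end{equation}
Let $H$ be the group of all these maps if $a\ne0$, and the group of maps of the first kind if $a=0$. Restriction identifies $H$ with $\Gal(k(u)/k(t))$.

\begin{lemma}\label{fiber}
Let $(x,y,z)$ be a solution of \eqref{system} in $\overline{k(t)}$ with $yz=P(x)$. Then either $F(x)=t$, or $y=z=Z(x)=E(x)=0$. Conversely, if $a\ne0$, then every root of $F(X)=t$ belongs to such a solution.
\end{lemma}

\begin{proof}
We compute
\[
t\,(yz)^q=(uz)^q\,uy^q+(vy)^q\,vz^q=(uz)^q(uz+a\xi)+(vy)^q(vy+a\xi).
\]
Here $vy$ and $uz$ have sum $R(x)$ and product $aP(x)$. So $F(x)=t$ unless $P(x)=0$. In the latter case $x\in k$, and we may assume $y=0$. Then $z=-v\xi(x)$ and $-v^q\xi(x)^q=u\xi(x)$. Since $u$ is transcendental, this forces $\xi(x)=z=R(x)=0$, and so $Z(x)=E(x)=0$.

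Conversely, suppose $F(x)=t$. After applying an element of $H$, we may assume that $v^{q+1}$ and $u^{q+1}$ are the first and second summands in \eqref{ab}. Put $y=\alpha/v$ and $z=\beta/u$. Then $yz=P$ and $vy+uz=R$. Also $z^q=uP^q/(\beta+a\xi)=y+u\xi$, and the remaining equation follows by symmetry.
\end{proof}

\begin{remark}
For even $q$ one has $D_{q+1}(X,b)=X^{q+1}(1+\T(b/X^2))$. Take $m=1$ in (c), and write $a=\gamma/(\gamma+1)$. Then
\[
(\gamma+1)^qF=\Bigl(\frac{\T(X)+\gamma}X\Bigr)^q\Bigl(\T(X)+\frac{\T(X)+\gamma}{\gamma+1}\,\T\Bigl(\frac{(\gamma^2+\gamma)X}{(\T(X)+\gamma)^2}\Bigr)\Bigr),
\]
which is the polynomial $f_\gamma$ of \cite[Thm.~1.2]{GRZ}. This accounts for the closed form of that polynomial, which was left unexplained in \cite[\S11]{GRZ}. The case $m=1$ of (b) has the ramification of the last case of \cite[Thm.~2.1]{GZ}, for which a separate treatment was announced there.
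\end{remark}

\section{The monodromy groups of the polynomials}\label{mono}

We now prove Theorems \ref{orth} and \ref{unit}. Take one of the two families of triples \eqref{hom}, and write $P_c=P_0+c$ and $F_c$ to show the dependence on $c$. The polynomials $\xi$ and $R$ are $\F_q$-linear and independent of $c$. So the solutions of \eqref{system} in $\overline{k(t)}$ form an $\F_q$-vector space $V$.

Give $x$ weight $1$, and give $y$ and $z$ a common weight strictly between $(\deg\xi)/q$ and $\deg R$. The leading terms of the three equations are then $z^q$, $y^q$ and a constant times $x^{\deg R}$. The Jacobian determinant is $\pm(R'+2a\xi')$, which is $\pm1$ if $h>0$ and $\pm(1-a)$ if $h=0$. Hence \eqref{system} defines a finite \'etale scheme of degree $q^2\deg R$ over $k[u,v]$. So $V$ has dimension $2m$ for the first family, and $2m+1$ for the second.

Put $Q(x,y,z)=yz-P_0(x)$. On $V$ we have $(yz)^q-yz=\xi(R+a\xi)$, so $Q^q=Q$ by \eqref{basic}. Thus $Q$ is a quadratic form $V\to\F_q$. Let $B$ be its polar form. Reduction at a place over a point of $\operatorname{Spec}k[u,v]$ is an isometry from $V$ onto the space of solutions at that point.

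The absolute Galois group of $k(t)$ acts on $V$ as follows: apply an automorphism to $(u,v,x,y,z)$, and then apply the element of $H$ which restores $(u,v)$. This action preserves $Q$. Let $\Gamma\le\mathrm O(V)$ be its image. The projection $(x,y,z)\mapsto x$ is equivariant. It is also injective: if $x=0$, then $y,z\in\F_{q^2}$ satisfy $z=y^q$ and $vy+uz=0$, so they vanish.

Let $V^0$ be the set of $(x,0,0)$ with $Z(x)=E(x)=0$. This subspace is zero, except for the second family with $p=2$, when it is a line.

\begin{lemma}\label{refl}
Let $a\ne0$ and $c\in\F_q^*$. The vectors in $V\setminus V^0$ of norm $c$ correspond to the roots of $F_c(X)=t$, and form one $\Gamma$-orbit of size $\deg F_c$. The reflection in each of them lies in $\Gamma$.
\end{lemma}

\begin{proof}
The correspondence is Lemma~\ref{fiber}. The roots are conjugate over $k(t)$, and they are separable because \eqref{system} is \'etale. It remains to find one reflection.

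Choose $\theta\in\F_{q^2}$ with $\theta^{q+1}=c$, and put $\zeta=-\theta^{1-q}$. Choose $u_0,v_0\in k$ with $u_0v_0=a$ and $u_0=\zeta v_0$. Then $e=(0,\theta,\theta^q)$ is a solution at $(u_0,v_0)$ of norm $c$, and is not in $V^0$. The second map in \eqref{H} fixes $(u_0,v_0)$. It sends a solution $w=(x,y,z)$ at this point to
\[
(x,\,\zeta z,\,\zeta^{-1}y)=w-\frac{y\theta^q+z\theta}{c}\,e=w-\frac{B(w,e)}{Q(e)}\,e .
\]
So an inertia element over $(u_0,v_0)$ which induces this map on $k(u)$ acts on $V$ as the required reflection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orth}]
Recall that a quadratic form of rank $2j$ or $2j+1$ on $\F_q^l$ takes a given nonzero value either $q^{l-1}$ times or $q^{l-1}\pm q^{l-1-j}$ times. For even rank the number is independent of the value, and the minus sign corresponds to plus type.

In case (a) we have $F=F_1$ for the first family. By Lemmas \ref{poly} and \ref{refl}, there are $q^{2m-1}-q^{m-1}$ vectors of norm $1$. So $Q$ is nondegenerate of plus type.

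In case (b) we have $F=F_{-\nu}$ for the second family. There are $q^{2m}-q^m$ vectors of norm $-\nu$, so the rank is $2m$ or $2m+1$. The function $F_{-1}$ has the same pole order at infinity, and a further pole at $X=1$. So there are more vectors of norm $-1$, and the rank is $2m+1$. The count also shows that the vectors of norm $-\nu$ are orthogonal to hyperplanes of minus type.

In both cases $\Gamma$ contains every reflection. Hence $\Gamma=\mathrm O(V)$, as our hypothesis excludes $\mathrm O_4^+(2)$. If $q$ is odd, then $F$ is an even function, and the roots of $f(X)-t$ correspond to the pairs of opposite vectors. This gives the asserted permutation groups.

Now consider case (c). Take the second family with $p=2$. The line $V^0$ lies in the radical of $B$, and $Q$ maps it onto $\F_q$. Regard \eqref{system} as a system in the unknowns $(Z,y,z)$, with
\[
\xi=Z^{q^h},\qquad R=Z^{q^{2h}}+Z+(1+a)Z^{q^h}+\delta .
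\]
For $\delta=0$ its solution space is $\overline V=V/V^0$. For $\delta=1$ it is the system attached to the triple (c). Its solutions then form an affine space $\cA$ over $\overline V$, with a compatible Galois action.

On $\cA$, the function $Y=yz+\sum_{j<h}Z^{q^j(q^h+1)}$ satisfies $Y^q+Y=\xi^2+\xi$. So $\phi=\T(Y)+\xi$ takes values in $\F_2$. It is a Galois-invariant quadratic function on $\cA$, with polar form $\T\circ B$. If we write $Y=x^{q^h}$, then the condition $\phi=1$ says that $Z=\T(x)+1$, and in that case $yz=P(x)$. A point of $\cA$ is determined by $Z$. So Lemma~\ref{fiber} identifies the points where $\phi=1$ with the roots of $F(X)-t$, and these roots are separable. Thus $\phi$ takes the value $1$ at exactly $(q^{2m}-q^m)/2$ of the $q^{2m}$ points of $\cA$.

This count forces $\T\circ B$, and hence $B$, to be nondegenerate on $\overline V$. The reflections in Lemma~\ref{refl} induce all transvections of $\overline V$, so $\Gamma$ induces $\mathrm{Sp}_{2m}(q)\cong\mathrm O_{2m+1}(q)$. The map $w\mapsto\phi(w+\cdot\,)+\phi(w)$ is an equivariant bijection from $\cA$ to the set of $\F_2$-valued quadratic forms with polar form $\T\circ B$. These are the traces of the $\F_q$-valued forms with polar form $B$, and the trace preserves the type. Counting zeros shows that the points with $\phi=1$ give the forms of minus type.

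Finally, all these permutation groups are primitive \cite{BHR,KL}, so $f$ is indecomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unit}]
Take the first family, with $a=0$ and with $2m$ in place of $m$. The expression in the theorem is $F_1$. It is a polynomial by Lemma~\ref{poly}, and it is a function of $X^{q+1}$ because $h$ is odd.

Here $v=0$, and \eqref{system} is \'etale over the whole $u$-line. At $u=0$ its solution space is the orthogonal sum of
\[
\{(x,0,0):x\in\F_{q^{2h}}\}\qquad\text{and}\qquad\{(0,y,y^q):y\in\F_{q^2}\}.
\]
In particular $V$ has vectors of norm $1$. By Lemma~\ref{fiber} they map into the set of roots of $F_1(X)-t$, and hence onto it. Counting them shows as before that $Q$ is nondegenerate.

Since $h$ is odd, the rule $\theta\cdot(x,y,z)=(\theta x,\theta^qy,\theta z)$ makes $V$ a vector space of dimension $2m$ over $\F_{q^2}$, on which $\Gamma$ acts linearly. Also $Q(\theta w)=\theta^{q+1}Q(w)$. So $Q$ comes from a unique hermitian form, and $\Gamma\le\mathrm{GU}_{2m}(q)$.

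An inertia element at $u=0$ fixes the first summand above, and multiplies the second by a scalar of order $q+1$. Since $\Gamma$ is transitive on the nonsingular points, it contains every $\mathrm{GU}_{2m}(q)$-conjugate of this element. These conjugates generate a noncentral normal subgroup on which the determinant takes all $q+1$ values. Hence $\Gamma=\mathrm{GU}_{2m}(q)$. The roots of $f(X)-t$ correspond to the nonsingular points, on which this group acts primitively \cite{BHR,KL}.
\end{proof}

\section{The remaining examples}

The first five cases of Theorem~\ref{main} are realized by elementary constructions. Those for (i), (ii) and (v) are classical.

\begin{lemma}\label{rest}
For large $n$, each group in \textup{(i)--(v)} is the socle of the monodromy group of a separable indecomposable polynomial over $k$.
\end{lemma}

\begin{proof}
For (i), use $X^n$ when $n\ne p$ is prime, and $X^q+X^{q-1}$, whose group is $\AGL_1(q)$.

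For (ii) and (v), consider $\sum_{i=1}^na_iX^i-t$ and $\sum_{i=1}^ma_iX^{(q^i-1)/(q-1)}-t$, with indeterminate $a_i$. Over $k(a_1,a_2,\dots)(t)$ their groups are $S_n$ and, by Dickson's theorem on the invariants of $\mathrm{GL}_m(q)$, $\PGL_m(q)$. Over $\overline{k(a_1,a_2,\dots)}(t)$ we get transitive normal subgroups, which have the same socles. By the Bertini--Noether theorem, a general specialization of the $a_i$ in $k$ preserves these groups.

Let $p$ be odd and $d\in\{q,2q\}$. Put $g=X^d+X^2+X+c$, choosing $c$ so that the unique critical value $b=g(-1/2)$ is nonzero. Then
\[
\frac{g(X)-g(Y)}{X-Y}=(X-Y)^{q-1}(X+Y)^{d-q}+(X+Y)+1
\]
is irreducible by Eisenstein's criterion. The inertia group over $b$ is generated by a transposition, so $g$ has group $S_d$.

If $d=q$, let $x\ne y$ be roots of $g(X)-t$, and put $w=(x-y)^2$. Then $x+y=-1-w^{(q-1)/2}$. So every symmetric polynomial in $x$ and $y$ lies in $k[w]$, and in particular $t=f(w)$ for a polynomial $f$. As $k(w)$ is the fixed field of the stabilizer of $\{x,y\}$, this gives (iii) for odd $p$.

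For (iv), the monodromy group of $g(X)^2$ is all of $S_d\wr S_2$, since it contains a transposition coming from $t=b^2$. Let $g(x)=\sqrt t=-g(y)$, and put $S=x+y$ and $W=x^2+y^2$. The equation $g(x)+g(y)=0$ reads
\[
S^q+W+S+2c=0\quad(d=q),\qquad W^q+W+S+2c=0\quad(d=2q).
\]
So $k[S,W]=k[w]$, where $w$ is $S$ or $W$ respectively. Hence $t=-g(x)g(y)$ is a polynomial in $w$. Its group is $S_d\wr S_2$ in the primitive product action.

Finally let $p=2$ and $g=X^q+X^3$. If $x\ne y$ are roots of $g(X)-t$ and $w=x+y$, then $xy=w^{q-1}+w^2$. So $t=(xg(y)+yg(x))/(x+y)$ equals $f(w)$, for a polynomial $f$ which does not depend on the pair. Thus the group of $g$ is transitive on unordered pairs, and hence is primitive. It contains a $3$-cycle coming from $t=0$, so it contains $A_q$. This gives (iii) for $p=2$.
\end{proof}

It remains to deduce the first theorem and the corollary of the introduction.

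\begin{proof}[Proof of Theorem~\ref{main}]
Propositions \ref{cand}, \ref{crossprop} and \ref{prodprop} show that for large $n$ the socle is on the list. Conversely, Lemma~\ref{rest} realizes (i)--(v), Theorem~\ref{orth} realizes (vi) and (vii), and Theorem~\ref{unit} realizes (viii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We must find the degrees in which $G$ can fail to be doubly transitive. The hypothesis on $n$ excludes (i), and the groups in (ii) and (v) are doubly transitive. Every degree in (vi) also occurs in (iii). The listed degrees are those of (iii), (iv), (vii) and (viii). In these four cases the groups we constructed preserve a nontrivial graph, given by intersection of pairs, by agreement in one coordinate, or by orthogonality. So they are not doubly transitive.
\end{proof}

\end{document}
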